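\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Hb}{\mathbb H}
\newcommand{\B}{\mathbf B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\hp}{\mathsf p}
\newcommand{\nr}{\operatorname{nr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\SL}{\operatorname{SL}}

\title[Quaternary theta series and mixing]{Fundamental Fourier coefficients of quaternary theta series and mixing with a power saving}
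\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve Kohnen's bound for fundamental Fourier coefficients of Jacobi forms of index $m$ by a power throughout the range $m\le |D|^{1/2-\delta}$. We also prove the conjectured bound for the Fourier--Jacobi coefficients of Yoshida lifts. Together these give an asymptotic formula for representations of binary forms by quaternary forms of square determinant, and the mixing conjecture of Michel and Venkatesh for definite quaternion algebras, when the relevant minimum lies between $|D|^{\delta}$ and $|D|^{1/2-\delta}$. Both results are unconditional and save a power of $|D|$.
\end{abstract}

\maketitle

\section{Introduction}

Consider a Siegel cusp form
\[
F(Z)=\sum_{T>0}a_F(T)e(\operatorname{Tr}(TZ))
\]
of degree two and weight $k$. We call $T$ fundamental if $-4\det(T)$ is a fundamental discriminant, and we write $\min(T)\ll\det(T)^{1/2}$ for the minimum of $T$. For fundamental $T$, Resnikoff and Salda\~na \cite{RS} predict $a_F(T)\ll\det(T)^{k/2-3/4+\epsilon}$. In level one, after work of Kitaoka \cite{Ki}, the estimate
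\begin{equation}\label{eq:known}
a_F(T)\ll_{F,\epsilon}\min(T)^{\alpha}\det(T)^{\frac k2-\frac12+\epsilon}
\end{equation}
was proved with $\alpha=\frac5{18}$ by Kohnen \cite{Ko} and recently with $\alpha=\frac16$ by Wang and Yi \cite{WY}. Assing \cite{As} gained a further power for fundamental $T$ with $\min(T)\le\det(T)^{7/25-\delta}$.

The exponent $\frac k2-\frac12$ is an important threshold. It is the best uniform exponent known under GRH \cite{CMS}. For the theta series of a quaternary form it is also the size of the main term, so that it has to be beaten in order to count representations. In this paper we do so for quaternary forms of square determinant, whenever $\min(T)$ stays a small power away from both of its extremes.

Let $r(Q,T)$ be the number of representations of $T$ by $Q$, and let $r(\gen Q,T)$ be Siegel's weighted average over the genus of $Q$. Our first result is the following.

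\begin{theorem}\label{th:rep}
Let $Q$ be a positive definite integral quaternary form of square determinant. For fundamental $T$ we have
\[
r(Q,T)=r(\gen Q,T)\Big(1+O\big(\min(T)^{-\frac12+\epsilon}\big)\Big)
+O\bigg(\Big(\frac{\min(T)^2}{\det(T)}\Big)^{\frac1{28}}\det(T)^{\frac12+\epsilon}\bigg).
\]
The implied constants depend only on $Q$ and $\epsilon$.
\end{theorem}

If $T$ is represented locally, then $r(\gen Q,T)\gg\det(T)^{1/2-\epsilon}$ by Siegel's theorems. So Theorem~\ref{th:rep} gives a local-global principle for $C(Q,\delta)\le\min(T)\le\det(T)^{1/2-\delta}$, and it saves a power once $\min(T)\ge\det(T)^\delta$. For comparison, Kim, Wieser and Yang \cite{KWY} treat all quaternary $Q$ and all large minima. They assume splitting conditions at two primes and obtain a lower bound for $r(Q,T)$. They reach an asymptotic formula when $\min(T)$ is at most a small power of $\det(T)$.

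Theorem~\ref{th:rep} is closely related to the mixing conjecture of Michel and Venkatesh \cite{MV}. Let $\B$ be a definite quaternion algebra over $\Q$ with a maximal order $\cO$, and put $[\B^\times]=\B^\times\R_{>0}\backslash\B^\times_\A$. Take a quadratic field $K\subset\B$ of discriminant $D$ and $g\in\B_\A^\times$ with $K\cap g\widehat\cO g^{-1}=\cO_K$. For $s\in\A_K^\times$ let $m$ be the least norm of an integral ideal in the class of $s$. The conjecture says that the integral below, taken with the probability measure, tends to $0$ as $m\to\infty$.

\begin{theorem}\label{th:mix}
Let $f_1,f_2$ be automorphic forms on $[\B^\times]$, one of them orthogonal to all characters. Then
\[
\int_{[K^\times]}f_1(tg)f_2(tsg)\,dt\ll_{f_1,f_2,\epsilon}
m^{-\frac12+\epsilon}+|D|^\epsilon\Big(\frac{m^2}{|D|}\Big)^{\frac1{28}}.
\]
\end{theorem}

This covers pairs of integer points on the sphere and pairs of supersingular reductions of CM elliptic curves. Ellenberg, Michel and Venkatesh \cite{EMV} proved mixing for $m\le|D|^{1/2-\delta}$ under a splitting condition. All $m$ were treated by Khayutin \cite{Kh}, assuming two split primes and no Siegel zeros, and by Blomer, Brumley and Khayutin \cite{BBK} under GRH. See also the preprint \cite{Mix}, which obtains split primes from the quasi-Riemann hypothesis. As far as we know, a power saving for $|D|^\delta\le m\le|D|^{1/2-\delta}$ was available only under the Lindel\"of hypothesis, and unconditionally only for $m$ below a small power of $|D|$. See \cite[Section~2]{BBK}.

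For cusp forms our method gives the following. The scalar-valued Yoshida lifts \cite{Yo} are recalled in Section~\ref{sec:app}.

\begin{theorem}\label{th:yos}
Let $F$ be a Yoshida lift of weight $k\ge2$ with Fourier--Jacobi coefficients $\phi_m$. Then $\|\phi_m\|\ll_{F,\epsilon}m^{\frac{k-1}2+\epsilon}$ for all $m$, and for fundamental $T$ we have
\[
a_F(T)\ll_{F,\epsilon}\Big(\frac{\min(T)^2}{\det(T)}\Big)^{\frac1{28}}\det(T)^{\frac k2-\frac12+\epsilon}.
\]
\end{theorem}

The bound for $\|\phi_m\|$ is the one conjectured by Kohnen \cite{Ko2} for forms of level one.

\begin{rem}
We gain nothing when $\min(T)\asymp\det(T)^{1/2}$, which is the case for most classes. In particular we do not improve the uniform exponent $\frac k2-\frac5{12}$ of \cite{WY}. The constant in Theorem~\ref{th:mix} is ineffective, because we use Siegel's bound for the class number.
\end{rem}

\subsection{Reduction to Jacobi forms}

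After a change of basis, $a_F(T)$ is a Fourier coefficient $c_{\phi_m}(n,r)$ of the Jacobi form $\phi_m$, where $m=\min(T)$ and $D=r^2-4mn=-4\det(T)$. For a Jacobi cusp form $f$ of index $m\ll|D|^{1/2}$, Kohnen \cite{Ko} showed that
\[
c_f(n,r)\ll|D|^\epsilon(|D|/m)^{\frac{k-1}2}\|f\|.
\]
Assing \cite{As} saved a factor $(|D|/m^{25/7})^{1/48}$, and asked whether one can save a power for all $m\le|D|^{1/2-\delta}$. The answer is yes.

\begin{theorem}\label{th:jac}
Fix $k,\nu\ge1$. Let $f$ be a Jacobi cusp form of weight $k$ and index $m$ for $\Gamma_1(\nu)\ltimes\Z^2$. Suppose that $D=r^2-4mn<0$ is a fundamental discriminant times a square dividing $\nu$, and that $m\le\nu|D|^{1/2}$. Then
\[
c_f(n,r)\ll_{k,\nu,\epsilon}|D|^\epsilon\Big(\frac{m^2}{|D|}\Big)^{\frac1{28}}\Big(\frac{|D|}m\Big)^{\frac{k-1}2}\|f\|.
\]
\end{theorem}

For $m=1$ this recovers the exponent of Iwaniec \cite{Iw} and Duke \cite{Du}. Together with the bound $\|\phi_m\|^2\ll m^{k-2/3+\epsilon}$ of \cite{WY}, it improves \eqref{eq:known} whenever $\min(T)\le\det(T)^{1/2-\delta}$.

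\begin{cor}
For a cusp form $F$ of weight $k$ for $\operatorname{Sp}_4(\Z)$ and fundamental $T$ we have $a_F(T)\ll_{F,\epsilon}\min(T)^{\frac5{21}}\det(T)^{\frac k2-\frac{15}{28}+\epsilon}$.
\end{cor}

\subsection{The method}

Let us explain the argument in terms of $L$-functions, although the proofs use no period formulae. Expand the function $\varphi(h)=f_1(h)f_2(hg^{-1}sg)$, of level about $m$, in eigenforms $\pi$. By Waldspurger's formula, the cuspidal part of the integral in Theorem~\ref{th:mix} is roughly at most
\begin{multline*}
|D|^{-\frac14}\sum_\pi|\langle\varphi,\pi\rangle|L(\tfrac12,\pi)^{\frac12}L(\tfrac12,\pi\times\chi_D)^{\frac12}\\
\le|D|^{-\frac14}\Big(\sum_\pi|\langle\varphi,\pi\rangle|^2L(\tfrac12,\pi)\Big)^{\frac12}\Big(\sum_\pi L(\tfrac12,\pi\times\chi_D)\Big)^{\frac12}.
\end{multline*}
The point is to separate the two central values in this way. Both moments can then be estimated unconditionally.

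The last sum corresponds to Theorem~\ref{th:jac}. Like \cite{As}, we use Iwaniec's average over an auxiliary level. What is new is that the Kloosterman sums reduce to a single fraction $e(D\overline{mb}/a)$, with no further oscillation modulo $m$. The index therefore costs nothing when we sum over $b$. When we sum over $a$ it costs only as much as we can afford.

The other sum is the Petersson norm of a theta lift of $\varphi$. We express it through Hecke operators of degree $\ell\ll\sqrt m$, exchange the roles of $\ell$ and $m$, and apply Deligne's bound. This exchange goes back to \cite{MV2} and was developed in \cite{Za}. Combining it with an approximate functional equation is the idea behind the fifth moment bounds of \cite{KY,BK}. We need all $m$, not only primes, and we handle oldforms and root numbers by an exact identity with an Epstein zeta function.

Sections~\ref{sec:kl}--\ref{sec:iw} contain the proof of Theorem~\ref{th:jac}. Section~\ref{sec:theta} bounds the Petersson norm, and Section~\ref{sec:app} proves Theorems~\ref{th:rep}--\ref{th:yos}. Implied constants may depend on $\epsilon$ and on all fixed data.

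\section{Kloosterman sums}\label{sec:kl}

In Sections~\ref{sec:kl}--\ref{sec:iw} we keep the assumptions of Theorem~\ref{th:jac} and put $\Delta=|D|/4m$. We may assume that $4\mid\nu$. For positive $c\equiv0\bmod\nu$ define
\[
H(c)=e\Big(-\frac{r^2}{2mc}\Big)\sideset{}{^*}\sum_{\substack{d\bmod c\\ d\equiv1\bmod\nu}}\ \sum_{\lambda\bmod c}
e\Big(\frac{(m\lambda^2+r\lambda+n)\overline d+nd-r\lambda}c\Big).
\]
The next lemma refines the evaluation in \cite[Lemma~2.1]{As}.

\begin{lemma}\label{lm:eval}
Let $\nu\mid t$. There is a $t$-periodic function $\Omega_t\ll t^{3/2+\epsilon}$ such that, for $(q,tmD)=1$,
\[
H(tq)=\Omega_t(q)\,q\Big(\frac Dq\Big)e\Big(\frac{2\Delta}{tq}\Big)\sum_{\substack{ab=q\\(a,b)=1}}e\Big(\frac{D\,\overline{mtb}}a\Big).
\]
\end{lemma}

\begin{proof}
The double sum factors as $H_tH_q$. Here $H_t$ is the sum modulo $t$ with its numerator multiplied by $\overline q$, and $H_q$ is the sum modulo $q$ with its numerator multiplied by $\overline t$. The congruence on $d$ occurs only in $H_t$. We detect it by additive characters and apply Weil's bound to the $d$-sum. This gives
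\[
H_t\ll t^{\frac12+\epsilon}\sum_{\lambda\bmod t}(m\lambda^2+r\lambda+n,t)^{\frac12}\ll t^{\frac32+\epsilon},
\]
since a quadratic polynomial of bounded content has $O(l^{1/2+\epsilon})$ roots modulo $l$.

In $H_q$ we evaluate first the Gauss sum and then the Sali\'e sum \cite[Lemma~12.4]{IK}. With $\epsilon_q^2=(\frac{-1}q)$ we get
\begin{align*}
H_q&=\epsilon_q\sqrt q\,e\Big(\frac{\overline{2mt}\,r^2}q\Big)\sideset{}{^*}\sum_{d\bmod q}\Big(\frac{mtd}q\Big)e\Big(-\frac{\overline{4mt}\,D(d+\overline d)}q\Big)\\
&=q\Big(\frac Dq\Big)e\Big(\frac{2n\overline t}q\Big)\sum_{v^2\equiv1\bmod q}e\Big(\frac{\overline{2mt}\,D(1+v)}q\Big),
\end{align*}
where we used $r^2=D+4mn$. The roots $v$ correspond to the coprime factorizations $q=ab$ through $v\equiv1\bmod a$ and $v\equiv-1\bmod b$. Then $(1+v)/q\equiv2\overline b/a\bmod1$. Finally
\[
\frac{2n\overline t}q-\frac{r^2}{2mtq}\equiv-\frac{2n\overline q}t+\frac{2\Delta}{tq}\bmod1,
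\]
so we can take $\Omega_t(q)=H_t\,e(-2n\overline q/t)$, extended by zero.
\end{proof}

We will also need two bounds for incomplete sums with a periodic weight.

\begin{lemma}\label{lm:inc}
Let $\Omega$ be $t$-periodic with $|\Omega|\le1$, let $I$ be an interval and let $\xi\in\Z$. Put $U=u/(u,t)$ and
\[
S=\sum_{b\in I,\ (b,u)=1}\Omega(b)e\Big(\frac{\xi\overline b}u\Big).
\]
Then
\[
S\ll u^\epsilon(\xi,u)\sqrt t\Big(\frac{|I|}{\sqrt u}+\sqrt u\Big)
\qquad\text{and}\qquad
S\ll u^\epsilon(\xi,u)\frac{|I|}U+tU.
\]
\end{lemma}

\begin{proof}
The Fourier coefficients of $\Omega$ have $\ell^1$-norm at most $\sqrt t$. For real $\alpha$, completion gives
\[
\sum_{b\in I,\ (b,u)=1}e\Big(\alpha b+\frac{\xi\overline b}u\Big)=\frac1u\sum_{y\bmod u}S(\xi,y;u)\sum_{b\in I}e\Big(\Big(\alpha-\frac yu\Big)b\Big).
\]
Weil's bound now yields the first estimate.

For the second we split $I$ into periods of length $tU$ and a remainder. Within one period fix $b$ modulo $t$. Then $\overline b$ runs over the units modulo $u$ in one class modulo $(u,t)$. After M\"obius inversion we have at most $\tau(u)$ sums of $e(\xi\,\cdot/u)$ over cosets of subgroups of $\Z/u\Z$. Such a sum vanishes unless the order of the subgroup divides $(\xi,u)$. So each period contributes at most $t\tau(u)(\xi,u)$.
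\end{proof}

\section{Jacobi forms}\label{sec:jac}

We refer to \cite{EZ} for the basic theory. Write $\tau=u+iv$ and $z=x+iy$. A Jacobi form of index $m$ has the expansions
\[
f=\sum_{n,r}c_f(n,r)e(n\tau+rz)=\sum_{\rho\bmod2m}h_\rho(\tau)\sum_{r\equiv\rho\bmod 2m}e\Big(\frac{r^2\tau}{4m}+rz\Big).
\]
Its Petersson norm is given by
\begin{equation}\label{eq:norm}
\begin{split}
\|f\|^2&=\int_{\Gamma_1(\nu)\backslash\Hb}\int_{\C/(\Z\tau+\Z)}|f|^2e^{-4\pi my^2/v}v^{k-3}\,dx\,dy\,du\,dv\\
&=\frac1{2\sqrt m}\int_{\Gamma_1(\nu)\backslash\Hb}\sum_\rho|h_\rho|^2v^{k-\frac52}\,du\,dv.
\end{split}
\end{equation}
The map $f(\tau,z)\mapsto f(\tau,lz)$ multiplies the index by $l^2$ and preserves the norm.

We need weight $2$, where the Petersson formula does not converge absolutely. The following inequality replaces it.

\begin{lemma}\label{lm:bessel}
There are a constant $C$ and a smooth function $g$ on $(0,\infty)$, depending only on $k$, with the following properties. The function $g$ vanishes on $(0,1]$ and satisfies $g(x),g'(x)\ll x^{-1/2}$. For $p=1$ and for primes $p\nmid\nu$ we have
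\[
\frac{\Delta^{\frac32-k}|c_f(n,r)|^2}{(p+1)\|f\|^2}\le C\sqrt m+\operatorname{Re}\sum_{\nu p\mid c}\frac{H(c)}{c^{3/2}}g\Big(\frac\Delta c\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth nonzero $\psi\ge0$ supported in $[1,2]$. For $\Gamma=\Gamma_1(\nu)\cap\Gamma_0(p)$ form the Poincar\'e series
\[
\mathbf P=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\sum_{\lambda\in\Z}\frac{\psi(\Delta\operatorname{Im}\gamma\tau)}{(c\tau+d)^k}
e\Big((m\lambda^2+r\lambda+n)\gamma\tau+\frac{(r+2m\lambda)z-mcz^2}{c\tau+d}\Big),
\]
where $(c,d)$ is the bottom row of $\gamma$. It has compact support modulo $\Gamma\ltimes\Z^2$. Let $\phi$ be $f$ or $\mathbf P$, and let $b(v)$ be the coefficient of $e(n\tau+rz)$ in $\phi$. Unfolding gives
\[
\langle\phi,\mathbf P\rangle_\Gamma=\frac{\Delta^{\frac32-k}}{2\sqrt m}\int_0^\infty b(v/\Delta)\psi(v)e^{-4\pi v}v^{k-\frac52}\,dv.
\]

For $\phi=\mathbf P$ we compute $b$ as in \cite[Section~II.2]{GKZ}. The terms with $c=0$ give $\psi(\Delta v)$. For $c\ne0$ we shift $\tau$ by $-d/c$ and $z$ by $\lambda/c$, and evaluate the Gaussian integral in $z$. The terms with lower left entry $\pm c$ then give
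\[
\big(H(c)+(-1)^k\overline{H(c)}\big)\int_\R(c\tau)^{-k}\Big(\frac\tau{2im}\Big)^{\frac12}\psi\Big(\frac{\Delta v}{c^2|\tau|^2}\Big)e\Big(-\Delta\tau-\frac\Delta{c^2\tau}\Big)du.
\]
Consequently
\[
\|\mathbf P\|_\Gamma^2=\frac{\Delta^{\frac32-k}}{2\sqrt m}\Big(C'+\frac1{\sqrt{2im}}\sum_{\nu p\mid c}\frac{H(c)+(-1)^k\overline{H(c)}}{c^{3/2}}g_0\Big(\frac\Delta c\Big)\Big),
\]
where
\[
g_0(x)=x^{k-\frac32}\int_\Hb\tau^{\frac12-k}\psi(v)\psi\Big(\frac{x^2v}{|\tau|^2}\Big)e\Big(-\tau-\frac{x^2}\tau\Big)e^{-4\pi v}v^{k-\frac52}\,du\,dv.
\]
This vanishes for $x\le1$. For large $x$, the substitution $u=xs$ gives
\[
g_0(x)=\int A(s,1/x)e(-x(s+1/s))\,ds,
\]
where $A$ is smooth up to $1/x=0$ and supported on $|s|\asymp1$. So $g_0,g_0'\ll x^{-1/2}$ by the second derivative test. The lemma follows from $|\langle f,\mathbf P\rangle_\Gamma|^2\le(p+1)\|f\|^2\|\mathbf P\|^2_\Gamma$ on taking real parts.
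\end{proof}

\section{The method of Iwaniec}\label{sec:iw}

We now prove Theorem~\ref{th:jac}. In this section $A\lesssim B$ means $A\ll|D|^\epsilon B$, and $a\sim A$ means $A\le a<2A$.

\subsection{Averaging over the level}

Put
\[
Z=|D|^{\frac12}/m,\qquad P=Z^{\frac27},\qquad\text{so that}\qquad4\Delta=mZ^2=|D|^{\frac12}Z.
\]
We may assume that $|D|$ is large. Suppose for now that $Z\ge|D|^\epsilon$. Let $\mathcal P$ be the set of primes $p\sim P$ not dividing $\nu mD$. Summing Lemma~\ref{lm:bessel} over $\mathcal P$ gives
\begin{equation}\label{eq:start}
\Delta^{\frac32-k}\frac{|c_f(n,r)|^2}{\|f\|^2}\lesssim P\sqrt m+|\mathcal S|,\qquad
\mathcal S=\sum_{p\in\mathcal P}\sum_{\nu p\mid c}\frac{H(c)}{c^{3/2}}g\Big(\frac\Delta c\Big).
\end{equation}

Write $c=tq$ with $t\mid(\nu mD)^\infty$ and $(q,\nu mD)=1$. Since $t\le\Delta$, there are $\lesssim1$ values of $t$. Fix one of them and a dyadic range $\Delta/c\sim X$ with $X\ge1$. Let $Y=\Delta/(tX)$, and write $D/(mt)=h/N$ in lowest terms. Then
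\begin{equation}\label{eq:NY}
N/Y\le4t^2XZ^{-2}.
\end{equation}

Insert Lemma~\ref{lm:eval}. The prime $p$ divides exactly one of $a$ and $b$. If it divides $a$, we use the reciprocity formula
\begin{equation}\label{eq:rec}
e\Big(\frac{h\overline{Nb}}a\Big)=e\Big(-\frac{h\overline a}{Nb}\Big)e\Big(-\frac{4\Delta}{tab}\Big)
\end{equation}
and exchange the names of $a$ and $b$. In both cases we replace $b$ by $pb$ and split dyadically. Up to the sign of $h$, this leaves sums
\[
\mathcal T=\sum_{p\in\mathcal P}\ \sum_{\substack{a\sim A,\ b\sim B\\(ab,\nu mD)=(a,pb)=1}}\Big(\frac D{pab}\Big)\Omega(pab)W(pab)\,e\Big(\frac{h\,\overline{N_2pb}}{N_1a}\Big).
\]
Here $PAB\asymp Y$ and $\{N_1,N_2\}=\{1,N\}$. The function $\Omega$ is $t$-periodic with $|\Omega|\le1$. The function $W$ is bounded and has total variation $O(X)$, by Lemma~\ref{lm:bessel}.

Put $E=|\mathcal T|/Y\ll1$. Since $q^{-1/2}g(\Delta/tq)\ll(t/\Delta)^{1/2}$, we have
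\begin{equation}\label{eq:SE}
\mathcal S\lesssim\Delta^{\frac12}\max t^{-\frac12}X^{-1}E,
\end{equation}
where the maximum is over all the sums $\mathcal T$ that occur.

\subsection{Estimation of $\mathcal T$}

\begin{lemma}\label{lm:T}
Let $U=N_1A/(N_1,t)$. Then
\begin{align}
E^2&\lesssim P^{-1}+X\sqrt t\,\big(U^{-\frac12}+\sqrt{N_1A}/B\big),\label{E1}\\
E^2&\lesssim P^{-1}+X\big(U^{-1}+tU/B\big),\label{E2}\\
E^2&\lesssim P^{-1}+X\sqrt t\,\big(P^{-1}+P\sqrt{N_2B}/A\big).\label{E3}
\end{align}
If $tU\le P$, then also
\begin{equation}\label{E4}
E\lesssim XtU|D|^{\frac12}/B.
\end{equation}
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz with $p$ inside and $a,b$ outside. By positivity we may let $b\sim B$ run over all integers coprime to $u=N_1a$. Open the square. The terms $p_1=p_2$ contribute $O(1/P)$ to $E^2$. For $p_1\ne p_2$ we remove $W(p_1ab)\overline{W(p_2ab)}$ by partial summation, at the cost of a factor $X$. The remaining $b$-sum is as in Lemma~\ref{lm:inc}, with
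\[
\xi\equiv h(p_2-p_1)\overline{N_2p_1p_2}\bmod u.
\]
Since $(h,u)=1$, we have $(\xi,u)=(p_2-p_1,u)$. The sum of this over $p_1\ne p_2$ is $\lesssim P^2$. The two bounds of Lemma~\ref{lm:inc} give \eqref{E1} and \eqref{E2}.

For \eqref{E3} we first use reciprocity to replace the exponential by $e(-h\overline{N_1a}/N_2pb)$. As in \eqref{eq:rec}, the extra factor can be absorbed in $W$. We apply Cauchy--Schwarz as before, but now let $a\sim A$ run over all integers coprime to $N_2b$. For $p_1\ne p_2$ the $a$-sum has modulus $u=N_2bp_1p_2\ge P^2$ and $\xi\equiv h(p_1-p_2)\overline{N_1}$. The first bound of Lemma~\ref{lm:inc} gives \eqref{E3}.

For \eqref{E4} fix $p$ and $a$, and let $M=[t,N_1a]\le2tU$. Expand the function $b\mapsto\Omega(pab)e(h\overline{N_2pb}/N_1a)$ in Dirichlet characters $\chi$ modulo $M$. The coefficients have $\ell^1$-norm at most $\sqrt M$. The conductor of $(\frac D\cdot)$ is $\gg|D|$, while $M\le2|D|^{1/7}$. So $\chi(\frac D\cdot)$ is a nonprincipal character modulo $M|D|$. After M\"obius inversion and partial summation, the P\'olya--Vinogradov inequality bounds each character sum by $\lesssim X\sqrt{M|D|}$.
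\end{proof}

\subsection{The endgame}

We claim that
\begin{equation}\label{eq:claim}
E^2\lesssim tX^2/P.
\end{equation}
This is trivial for $t>P$, so let $t\le P$. Since $A\le U$, we have $B\gg\Delta/(tXPU)$. There are three cases.

Suppose that $U\ge P^2$. By \eqref{eq:NY} and $Z=P^{7/2}$,
\[
\frac{\sqrt{N_1A}}B\cdot\frac{P\sqrt{N_2B}}A\asymp P^{\frac32}\Big(\frac NY\Big)^{\frac12}\ll\frac{t\sqrt X}{P^2}.
\]
So one of the two factors is $\ll t^{1/2}X^{1/4}/P$, and \eqref{E1} or \eqref{E3} gives the claim.

Suppose that $P/(tX)\le U<P^2$. Then $X/U\le tX^2/P$. Also $\Delta\gg P^7$ gives $XtU/B\ll t^2X^2/P^2\le tX^2/P$. So \eqref{E2} applies.

Finally, if $U<P/(tX)$, then \eqref{E4} gives $E\lesssim(tXU)^2P/Z\le P^{-1/2}$.

By \eqref{eq:SE} and \eqref{eq:claim} we have $\mathcal S\lesssim\Delta^{1/2}P^{-1/2}$. The term $P\sqrt m=2\Delta^{1/2}P/Z$ in \eqref{eq:start} is smaller. Hence
\[
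|c_f(n,r)|^2\lesssim\Delta^{k-1}Z^{-\frac17}\|f\|^2.
\]
If $\nu^{-1}\le Z<|D|^\epsilon$, the same bound follows from Lemma~\ref{lm:bessel} with $p=1$, on estimating the sum trivially by Lemma~\ref{lm:eval}. This proves Theorem~\ref{th:jac}.

\section{Theta series}\label{sec:theta}

\subsection{Notation}

Let $d_\B$ be the discriminant of $\B$. We write $\nr$ and $\tr$ for the reduced norm and trace, and $\beta^0\in\B^0$ for the trace zero part of $\beta$. For $y\in\B_\A^\times$ let $n(y)\in\Q_{>0}$ generate $\nr(y_f)\widehat\Z$. Conditions such as $y\in\widehat\cO$ refer to the finite part $y_f$. The quotient $[\B^\times]$ has volume one, and $\mathrm R(y)$ denotes right translation.

Fix $\nu$ with $2d_\B\mid\nu$, and let $U_\nu=\widehat\cO^\times\cap(1+\nu\widehat\cO)$. Let $\mathcal V$ be the finite-dimensional space of $U_\nu$-invariant automorphic forms whose $\B_\infty^\times$-types have dimension below a fixed bound. It is stable under the centre, under $\widehat\cO^\times$, and under $\B_v^\times$ for all ramified places $v$. Our estimates are uniform for $f_1,f_2$ in bounded subsets of $\mathcal V$.

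By the Jacquet--Langlands correspondence and Deligne's theorem, the orthogonal complement of the characters is tempered at all $p\nmid d_\B$. So \cite[Theorem~2 and its corollary]{CHH} gives the following. Let $S$ be a finite set of such primes. Let $F_1,F_2$ be automorphic forms, one of them orthogonal to the characters. If the translates of each $F_i$ under $\prod_{p\in S}\cO_p^\times$ span a space of dimension at most $M$, then
\begin{equation}\label{eq:chh}
|\langle F_1,\mathrm R(y)F_2\rangle|\le M\|F_1\|\|F_2\|\prod_{p\in S}\Xi(y_p).
\end{equation}
Here $\Xi(y_p)\le(i+1)p^{-i/2}$ if $y_p$ is a scalar multiple of a primitive matrix whose determinant has valuation $i$.

Let $\xi\in\B_\A^\times$ with $\xi\in\widehat\cO$ and $n(\xi)=m$. Let $l(\xi)$ be the largest integer $l$ with $\xi\in l\widehat\cO$. Put
\[
\varphi_\xi=f_1\cdot\mathrm R(\xi)f_2,\qquad\varphi_\xi^0=\varphi_\xi-\int_{[\B^\times]}\varphi_\xi.
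\]
Let $\Phi$ be the indicator function of a union of cosets in $\widehat\cO/\nu\widehat\cO$. Fix a homogeneous harmonic polynomial $\hp$ of degree $j$ on $\B^0_\infty$. Define
\[
\theta_\xi(h;\tau,z)=\sum_{\beta\in\B}\Phi(h^{-1}\beta h\xi)\,\hp(mh_\infty^{-1}\beta^0h_\infty)\,e\big(m\nr(\beta)\tau+\nu m\tr(\beta)z\big).
\]
With the form $m\nr$, the lattice $L_h=\B\cap h\widehat\cO\xi^{-1}h^{-1}$ is even of level $d_\B$ and contains $1$. The sum runs over cosets in $L_h/\nu L_h$, and $\hp$ depends only on the component orthogonal to $1$. By the transformation law for theta series, $\theta_\xi$ is a Jacobi form of weight $j+2$ and index $\nu^2m$ for $\Gamma_1(\nu^2d_\B)\ltimes\Z^2$.

\begin{prop}\label{pr:norm}
The Jacobi form $\phi_\xi=\int_{[\B^\times]}\varphi^0_\xi(h)\theta_\xi(h;\cdot,\cdot)\,dh$ is cuspidal, and
\[
\|\phi_\xi\|\ll l(\xi)\,m^{\frac{j-1}2+\epsilon}.
\]
\end{prop}

\subsection{A theta integral}

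View $\B_\infty$ as a Euclidean space with $|\beta|^2=\nr(\beta)$. We identify $\wedge^2\B_\infty$ with $\B^0_\infty\oplus\B^0_\infty$ by
\[
\beta\wedge\gamma\mapsto\tfrac12\big((\gamma\overline\beta)^0,(\overline\beta\gamma)^0\big).
\]
Then $\omega=(y,y')$ has $|\omega|^2=2|y|^2+2|y'|^2$ and Pfaffian $\operatorname{Pf}(\omega)=|y|^2-|y'|^2$. If $I$ is a lattice of covolume one, then $(\wedge^2I,\operatorname{Pf})$ is even and unimodular. Let $I^*$ be the Euclidean dual of $I$, let $\mathcal F$ be the standard fundamental domain for $\SL_2(\Z)$, and put $G(t)=e^{-\pi t}/(\pi t)$.

For $j=0$ the next identity is known in string theory, see \cite{OP}. We include a proof.

\begin{lemma}\label{lm:eps}
There are a homogeneous polynomial $\tilde\hp$ of degree $2j$ and a constant $C$ such that, for all lattices $I\subset\B_\infty$ of covolume one,
\begin{multline*}
\int_{\mathcal F}\ \sum_{0\ne(y,y')\in\wedge^2I}\hp(y)\overline{\hp(y')}\,e(\tau|y|^2-\overline\tau|y'|^2)\,v^{j-\frac12}\,du\,dv\\
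=C+\sum_{0\ne\beta\in I}\tilde\hp(\beta)G^{(j)}(|\beta|^2)+(-1)^j\sum_{0\ne\beta\in I^*}\tilde\hp(\beta)G^{(j)}(|\beta|^2).
\end{multline*}
\end{lemma}

\begin{proof}
First let $\hp=1$. Let $\zeta_I(s)$ be the continuation of $\sum_{\beta\neq0}|\beta|^{-2s}$. Riemann's integral representation gives
\[
\pi^{-1}\zeta_I(1)=-2+\sum_{0\ne\beta\in I}G(|\beta|^2)+\sum_{0\ne\beta\in I^*}G(|\beta|^2).
\]
So it is enough to show that $\Theta=v^{3/2}\sum_{\omega\in\wedge^2I}e^{-\pi v|\omega|^2}e(u\operatorname{Pf}\omega)$ satisfies
\begin{equation}\label{eq:reg}
\int_{\mathcal F,\ v\le V}\Theta\,\frac{du\,dv}{v^2}=2\sqrt V+\pi^{-1}\zeta_I(1)+o(1)\qquad(V\to\infty).
\end{equation}

Choose a primitive $\beta_0\in I$ and let $\varrho=|\beta_0|$. Let $J$ be the projection of $I$ to $\beta_0^\perp\cong\R^3$. Then $I=\{w+(n+b\cdot w)\beta_0:w\in J,\ n\in\Z\}$ for some $b\in\R^3$. The cross products of vectors in $J$ span $J'=\varrho^{-1}J^*$. The elements $\omega\in\wedge^2I$ correspond to pairs $(w,x)\in J\oplus J'$, with
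\[
|\omega|^2=\varrho^2|w+x\times b|^2+|x|^2,\qquad\operatorname{Pf}(\omega)=\varrho\,w\cdot x.
\]
Poisson summation in $w$ gives
\[
\Theta=\varrho^{-2}\sum_{x,x'\in J'}\exp\big(-\pi|x\tau+x'|^2/v\big)\,e\big(\varrho\,b\cdot(x\times x')\big).
\]
We unfold according to the rank of $(x,x')$. Rank zero contributes $\pi/(3\varrho^2)+o(1)$. Rank one contributes
\[
\varrho^{-2}\int_0^V\sum_{0\ne x'\in J'}e^{-\pi|x'|^2/v}\,\frac{dv}{v^2}+o(1)=2\sqrt V+\pi^{-1}\zeta_{J^*}(1)+o(1).
\]
In rank two, $w=\varrho\,x\times x'$ lies in $J$. The number of $\SL_2(\Z)$-orbits with given $w$ is $\sigma(w)=\sum_{w\in dJ}d$. For each orbit, twice the integral of the Gaussian over $\Hb$ is $2\varrho e^{-2\pi|w|/\varrho}/|w|$. So the constant in \eqref{eq:reg} is
\[
\frac\pi{3\varrho^2}+\frac{\zeta_{J^*}(1)}\pi+\frac2\varrho\sum_{0\ne w\in J}\frac{\sigma(w)}{|w|}e^{-2\pi|w|/\varrho}e(b\cdot w).
\]
On the other hand, Poisson summation in $n$ gives
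\[
\zeta_I(1)=\frac{\pi^2}{3\varrho^2}+\frac\pi\varrho\zeta_J(\tfrac12)+\frac\pi\varrho\sum_{0\ne w\in J}\sum_{d\ne0}\frac{e^{-2\pi|dw|/\varrho}}{|w|}e(d\,b\cdot w).
\]
Since $\zeta_J(\frac12)=\varrho\pi^{-1}\zeta_{J^*}(1)$ by the functional equation, \eqref{eq:reg} follows.

Now let $j>0$. The identity just proved holds for every Euclidean metric of determinant one. By analytic continuation it holds for the complex metric $|\beta|^2+s(\lambda\cdot\beta)^2$, where $s$ is small and $\lambda\in\B\otimes\C$ has norm zero. The dual metric is $|\beta|^2-s(\lambda\cdot\beta)^2$, and the metric on $\wedge^2$ is
\[
|\omega|^2+s\nr(y\lambda+\lambda y')=|\omega|^2-s\tr(y\lambda y'\overline\lambda).
\]
As $\lambda$ runs over the matrices of rank one, $\tr(y\lambda y'\overline\lambda)$ runs over the products $l_1(y)l_2(y')$ of two nonzero isotropic linear forms. Differentiating $j$ times at $s=0$ proves the identity with $l_1(y)^jl_2(y')^j$ in place of $\hp(y)\overline{\hp(y')}$. The $j$-th powers of isotropic linear forms span the harmonic polynomials of degree $j$, so we are done.
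\end{proof}

\subsection{Proof of Proposition~\ref{pr:norm}}

We have $\phi_{l\xi}(\tau,z)=l^j\phi_\xi(\tau,lz)$, so we may assume that $l(\xi)=1$. By linearity we may also assume that $\Phi$ is supported on one coset. We abbreviate $\varphi=\varphi_\xi$.

\emph{Step 1: ternary theta series.} Let $\Lambda=\{u\in\B^0:u\xi\in\nu\widehat\cO\}$, with the form $m\nr$. Let $\Lambda^\#$ be its dual for the bilinear form $m\tr(u\overline{u'})$. For $\mu\in\Lambda^\#/\Lambda$ put
\[
\vartheta_\mu(\tau)=\int_{[\B^\times]}\varphi^0(h)\sum_{\substack{u\in\B^0\\h^{-1}uh\in\mu+\widehat\Lambda}}\hp(\sqrt m\,h_\infty^{-1}uh_\infty)\,e(m\nr(u)\tau)\,dh.
\]
The vector $(\vartheta_\mu)$ transforms with weight $j+\frac32$ under the unitary Weil representation of $\Lambda^\#/\Lambda$. It has no constant term, because $\int\varphi^0=0$.

Consider the terms of $\theta_\xi$ with $\nu m\tr(\beta)=\rho$. If there are any, then $h^{-1}\beta^0h$ runs over one coset $\mu+\widehat\Lambda\subset\widehat\Lambda^\#$. Two values $\rho,\rho'$ give the same coset only if $\frac{\rho-\rho'}{2\nu m}\xi\in\nu\widehat\cO$, that is, if $\rho\equiv\rho'\bmod2\nu^2m$. So the nonzero components $h_\rho$ of $\phi_\xi$ are functions $m^{j/2}\vartheta_\mu$ with distinct $\mu$. Hence $\phi_\xi$ is cuspidal, and \eqref{eq:norm} gives
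\[
\|\phi_\xi\|^2\ll m^{j-\frac12}\mathcal N,\qquad\mathcal N=\int_{\mathcal F}\sum_\mu|\vartheta_\mu|^2v^{j-\frac12}\,du\,dv.
\]
It remains to prove that $\mathcal N\ll m^{-1/2+\epsilon}$.

\emph{Step 2: two orders.} Let $\cR=\B\cap\widehat\cO\cap\xi\widehat\cO\xi^{-1}$, an Eichler order. Define its Atkin--Lehner element $w\in\widehat\B^\times$ as follows. For $p\mid d_\B$ let $w_p$ be a uniformizer. For the other $p\mid m$, write $\xi_p=k_1\operatorname{diag}(p^i,1)k_2$ with $k_1,k_2\in\cO_p^\times$, and let $w_p=k_1\left(\begin{smallmatrix}0&p^i\\1&0\end{smallmatrix}\right)k_1^{-1}$. Elsewhere let $w_p=1$. Then $w$ normalizes $\widehat\cR$, the Euclidean dual of $\widehat\cR$ is $2w^{-1}\widehat\cR$, and $\cR$ has covolume $n(w)/4\asymp m$. Both $w^{-1}\xi$ and $w^2$ preserve $\mathcal V$. So each of $\varphi$ and $\mathrm R(w)\varphi$ has the form $f\cdot\mathrm R(w)f'$ with bounded $f,f'\in\mathcal V$.

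Let $\kappa$ be the covolume of $\sqrt m\Lambda$ in $\B_\infty^0$. The lattice $\widehat\Lambda\xi$ is the orthogonal complement of the primitive vector $\nu\xi$ in $\nu\widehat\cO$. Hence the rational number $\kappa^2/m$ is $\asymp1$ and is a unit at all $p\nmid\nu$.

Let $\cC$ be the $\Z$-span of $1$ and the products $muu'$ with $u,u'\in\Lambda$. This is the image of the even Clifford algebra of $\Lambda$, so it is an order. Up to units of $\widehat\Z$ we have $muu'=(u\xi)\overline{(u'\xi)}$ and $\xi^{-1}muu'\xi=\overline{(u\xi)}(u'\xi)$. Thus $\cC\subset\cR$. The projection of $\cC$ to $\B^0$ is spanned by the cross products of $\sqrt m\Lambda$, so it equals $2\kappa\sqrt m\Lambda^\#$. Therefore $\cC$ has covolume $\kappa^2$. The index $c=[\cR:\cC]$ is bounded, and all its prime factors divide $\nu$.

The unimodular lattice $\wedge^2(\kappa^{-1/2}\cC)$ lies in $\sqrt m(\Lambda^\#\oplus\Lambda^\#)$. By duality it contains $\sqrt m(\Lambda\oplus\Lambda)$. It also contains the diagonal, which comes from $1\wedge\cC$. These two sublattices already generate a unimodular lattice, so
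\begin{equation}\label{eq:glue}
\wedge^2(\kappa^{-\frac12}\cC)=\sqrt m\,\{(u,u')\in\Lambda^\#\oplus\Lambda^\#:u-u'\in\Lambda\}.
\end{equation}

\emph{Step 3: unfolding.} Open the square in $\mathcal N$, with variables $h_1$ and $h_2$. Let $I$ be the lattice $h_{1,\infty}^{-1}(\B\cap h_1\widehat\cC h_2^{-1})h_{2,\infty}$, rescaled to covolume one. Up to a scalar, the map $\beta\mapsto h_1^{-1}\beta h_2$ acts on $\wedge^2$ by conjugating the two components by $h_1$ and $h_2$. So \eqref{eq:glue} shows that the sum over $\mu,u,u'$ is the sum over $\wedge^2I$ in Lemma~\ref{lm:eps}. The zero vector and the constant $C$ drop out, because $\int\varphi^0=0$.

Apply Lemma~\ref{lm:eps} and unfold the sums over $\beta\in\B^\times$. In the dual sum substitute $y\mapsto c^{-1}w^{-1}y$. This expresses $\mathcal N$, up to signs, as a sum of two integrals
\[
\mathcal J=\int_{\B^1_\infty\times\widehat\B^\times}\tilde\hp(y_\infty)\Psi(y_f)\,G_j\Big(\frac{n(y)}Y\Big)\langle\varphi',\mathrm R(y)\varphi^0\rangle\,dy.
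\]
Here $G_j(t)=t^jG^{(j)}(t)\ll e^{-t}/t$, and
\[
(\Psi,Y,\varphi')=(1_{\widehat\cC},\ \kappa,\ \varphi^0)\quad\text{or}\quad(1_{cw\widehat{\cC^*}},\ c^2n(w)/\kappa,\ \mathrm R(w)\varphi^0).
\]
In both cases $Y\asymp\sqrt m$, the function $\Psi$ is supported in $\widehat\cR$, and $\Psi_p=1_{\cR_p}$ for $p\nmid\nu$.

The group $\B^1_\infty\widehat\cR^\times$ has volume $\ll1/m$. We also have
\begin{equation}\label{eq:count}
\#\{y\in\cR_p:v_p(\nr y)=i\}/\cR_p^\times\le4(i+1)p^i.
\end{equation}
This is clear for $p\mid d_\B$. Otherwise give $\cR_p$ additive volume one. Each coset has volume at least $\frac14p^{-2i}$. The set where $p^i\mid\nr y$ has volume at most $(i+1)p^{-i}$, since the norm form splits off a hyperbolic plane. This proves \eqref{eq:count}.

We must show that $\mathcal J\ll Ym^{-1+\epsilon}$. Since $\mathcal N^{1/2}$ is a seminorm in $\varphi$, we may assume that $\varphi=f_1\cdot\mathrm R(w)f_2$, with $f_1,f_2\in\mathcal V$ in irreducible representations.

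\emph{Step 4: one of $f_1,f_2$ is a multiple of a character.} Then $\varphi$ or $\mathrm R(w)^{-1}\varphi$ is a bounded vector of $\mathcal V$ in an irreducible representation $\pi$. The substitution $y\mapsto wyw^{-1}$ reduces the second case to the first. If $\pi$ is trivial, then $\varphi^0=0$.

Otherwise the integral over the primes not dividing $\nu m$ produces the unnormalized Hecke eigenvalues $\lambda_\pi(\ell)$. The series $\sum_{(\ell,\nu m)=1}\lambda_\pi(\ell)\ell^{-s}$ is a partial $L$-function of a cusp form with centre $s=1$, or a partial product $L(s,\chi)L(s-1,\chi)$ with $\chi\ne1$. So it is entire, and it is $\ll m^\epsilon|s|^{O(1)}$ on $\operatorname{Re}s=1+\epsilon$. By Mellin inversion,
\[
\sum_{(\ell,\nu m)=1}\lambda_\pi(\ell)G_j(\ell_0\ell/Y)\ll m^\epsilon(Y/\ell_0)^{1+\epsilon}.
\]
Summing over $\ell_0\mid(\nu m)^\infty$ with \eqref{eq:count} gives $\mathcal J\ll Ym^{-1+\epsilon}$.

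\emph{Step 5: both $f_1,f_2$ are orthogonal to the characters.} By \eqref{eq:chh} we have $\int\varphi\ll m^{-1/2+\epsilon}$. Up to its mean, $\varphi'$ equals $f_3\cdot\mathrm R(w)f_4$ with bounded $f_3,f_4\in\mathcal V$. Let $y\in\widehat\cR$ and $y'=w^{-1}yw\in\widehat\cR$. Regrouping the four factors gives
\[
\langle\varphi',\mathrm R(y)\varphi^0\rangle=\int_{[\B^\times]}F_1\cdot\mathrm R(w)F_2+O(m^{-1+\epsilon}),
\]
where $F_1=f_3\overline{\mathrm R(y)f_1}$ and $F_2=f_4\overline{\mathrm R(y')f_2}$.

Put $\ell=n(y)$ and $\ell_0=(\ell,m^\infty)$. The function $F_1$ is bounded and invariant under $U_\nu\cap yU_\nu y^{-1}$, and similarly for $F_2$. Let $S$ be the set of primes dividing $m$ but not $d_\B$. Then \eqref{eq:chh} applies with $M\ll m^\epsilon\ell_0$. So the parts of $F_1,F_2$ orthogonal to the characters contribute $\ll\ell_0m^{-1/2+\epsilon}$.

The Cartan decomposition shows that $\nr(U_\nu\cap yU_\nu y^{-1})=\nr(U_\nu)$. Hence only characters from a fixed finite set occur in $F_1$ and $F_2$. Their coefficients are matrix coefficients at $y$ and $y'$, and $y_p=y'_p$ for $p\nmid\nu m$. Using \eqref{eq:chh} again, we find
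\[
\langle\varphi',\mathrm R(y)\varphi^0\rangle\ll\ell_0m^{-\frac12+\epsilon}+\prod_{p\nmid\nu m}\Xi(y_p)^2.
\]
Together with \eqref{eq:count} this gives
\[
\mathcal J\ll\frac Ym\Big(m^{-\frac12+\epsilon}\sum_{\ell\ge1}\ell^\epsilon\ell_0e^{-\ell/Y}
+Y^\epsilon\sum_{y\in(\widehat\cR\cap\widehat\B^\times)/\widehat\cR^\times}\frac{\prod_{p\nmid\nu m}\Xi(y_p)^2}{n(y)^{1+\epsilon}}\Big).
\]
The first sum is $\ll Ym^\epsilon$. The second is an Euler product. Its factors are $O_\epsilon(1)$ for $p\mid\nu m$ and $1+O(p^{-1-\epsilon})$ otherwise, so it is $\ll m^\epsilon$. As $Y\asymp\sqrt m$, we obtain $\mathcal J\ll Ym^{-1+\epsilon}$. This completes the proof. \qed

\section{The applications}\label{sec:app}

Let $m\le|D|^{1/2}$, where $D=r^2-4mn<0$ is a fundamental discriminant times a bounded square. Put $\eta=(m^2/|D|)^{1/28}$. Theorem~\ref{th:jac} and Proposition~\ref{pr:norm} give
\begin{equation}\label{eq:key}
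c_{\phi_\xi}(n,\nu r)\ll l(\xi)\,m^{-1}|D|^{\frac{j+1}2+\epsilon}\eta.
\end{equation}

\subsection{Yoshida lifts}

The group $\mathbf G=\{(g_1,g_2)\in\B^\times\times\B^\times:\nr g_1=\nr g_2\}$ maps onto $\operatorname{SO}(\B,\nr)$, locally and globally. Give $[\mathbf G]=\mathbf G(\Q)\R_{>0}\backslash\mathbf G(\A)$ volume one. For a lattice $L$ with $\nu\cO\subset L\subset\cO$, the lattices $L_g=\B\cap g_1\widehat Lg_2^{-1}$ run through the genus of $L$. Define
\begin{multline*}
F\begin{pmatrix}\tau&z\\z&\tau'\end{pmatrix}=\int_{[\mathbf G]}f_1(g_1)f_2(g_2)\sum_{x,x'\in L_g}\hp\big(g_{1,\infty}^{-1}(x'\overline x)^0g_{1,\infty}\big)\\
\cdot e\big(\nr(x')\tau+\tr(x'\overline x)z+\nr(x)\tau'\big)\,dg.
\end{multline*}
This is a Siegel modular form of weight $k=j+2$. We call it a Yoshida lift if $f_1,f_2$ lie in irreducible representations that are not contragredient to each other. In the classical construction $L$ is an Eichler order.

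The group $\mathbf G(\Q)$ is transitive on the $x\in\B$ of norm $m$. Fix one such $x$. Write $g=(h,x^{-1}h\xi)$ with $\nr\xi=m$, and write $x'=\beta x$. With $\Phi=1_{\widehat L}$, unfolding gives
\begin{equation}\label{eq:FJ}
\phi_m(\tau,\nu z)=\int_{\xi\in\widehat L,\ \nr\xi=m}\ \int_{[\B^\times]}\varphi_\xi(h)\theta_\xi(h;\tau,z)\,dh\,d\xi.
\end{equation}
The same unfolding shows that the set of $\xi\in l\widehat\cO$ has measure $r(\gen\cO,m/l^2)\ll(m/l^2)^{1+\epsilon}$. Hence $\int l(\xi)\,d\xi\ll m^{1+\epsilon}$.

\begin{proof}[Proof of Theorem~\ref{th:yos}]
For a Yoshida lift we have $\int\varphi_\xi=0$, so the inner integral in \eqref{eq:FJ} is $\phi_\xi$. The first bound follows from Proposition~\ref{pr:norm}. The second follows from \eqref{eq:key} with $m=\min(T)$.
\end{proof}

\subsection{Quaternary forms}

\begin{proof}[Proof of Theorem~\ref{th:rep}]
Since its determinant is a square, $Q$ is the norm form on a lattice $L$ in a definite quaternion algebra $\B$. Replace $(L,T)$ by $(cL,c^2T)$ for a fixed integer $c$, so that $\nu\cO\subset L\subset\cO$ for some $\nu$. Take $\hp=1$, and let $f_1=f_2$ be the indicator function of $\B^\times\B_\infty^\times U_\nu$. On the support of $f_1\otimes f_2$ in $[\mathbf G]$, the lattice $L_g$ is isometric to $L$. Therefore
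\[
a_F(T)=V\,r(L,T),\qquad V=\int_{[\mathbf G]}f_1\otimes f_2>0.
\]

Let $m=\min(T)$ and take the coefficient at $(n,\nu r)$ in \eqref{eq:FJ}. Only those $\xi$ with $l(\xi)^2\mid D$ contribute, so $l(\xi)$ is bounded. By \eqref{eq:key}, the functions $\varphi_\xi^0$ contribute $O(|D|^{1/2+\epsilon}\eta)$.

Since $\nr\xi$ is rational, the projections of $f_1,f_2$ to the characters contribute exactly $V$ to $\int\varphi_\xi$. So $\int\varphi_\xi=V+O(m^{-1/2+\epsilon})$ by \eqref{eq:chh}. The coefficients of $\theta_\xi$ are nonnegative. By \eqref{eq:FJ} with $f_1=f_2=1$, their integral over $h$ and $\xi$ is $r(\gen L,T)$. Hence the means contribute $(V+O(m^{-1/2+\epsilon}))\,r(\gen L,T)$. Dividing by $V$ proves the theorem.
\end{proof}

\subsection{Mixing}

\begin{proof}[Proof of Theorem~\ref{th:mix}]
Let $f_1,f_2$ be invariant under $U_{\nu_0}$ with $2d_\B\mid\nu_0$, and put $\nu=\nu_0^5$. After multiplying $s$ by an element of $K^\times$, it generates a primitive integral ideal $\mathfrak a$ of norm $m\le|D|^{1/2}$. Write $\mathfrak a^{-1}=\Z+\Z\beta$ with $\beta=(r+\sqrt D)/2m$, and let $n=m\nr\beta$. Then $\xi=g^{-1}sg$ lies in $\widehat\cO$ and has $l(\xi)=1$. By \eqref{eq:chh} we have $\int\varphi_\xi\ll m^{-1/2+\epsilon}$. So it suffices to bound
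\[
\Pi(h_\infty)=\int_{[K^\times]}\varphi^0_\xi(tg_fh_\infty)\,dt.
\]
This is a polynomial of bounded degree in the point $h_\infty^{-1}\beta^0h_\infty/|\beta^0|$ of the sphere $S^2$.

Let $\Phi$ be the indicator function of $g^{-1}\beta sg+\nu\widehat\cO$. Put $U'_\nu=U_\nu\cap\xi U_\nu\xi^{-1}$ and $\mathcal X=\{h\in\widehat\B^\times:\Phi(h^{-1}\beta h\xi)=1\}$. We claim that
\begin{equation}\label{eq:supp}
\widehat K^\times g_fU'_\nu\subset\mathcal X\subset\widehat K^\times g_fU'_{\nu_0}.
\end{equation}

The first inclusion is immediate. For the second let $h\in\mathcal X$ and work at a prime $p$. Consider the embeddings $\iota_0(\alpha)=g^{-1}\alpha g$ and $\iota_1(\alpha)=h^{-1}\alpha h$ of $K_p$. For $\alpha\in\mathfrak a_p^{-1}$ we have $\iota_1(\alpha)\xi\equiv\iota_0(\alpha s)\bmod\nu\cO_p$. Taking $\alpha=s^{-1}$ shows that $\varepsilon=\iota_1(s)^{-1}\xi$, which has norm one, lies in $U_{\nu,p}$. Hence $\iota_1(\alpha s)=\iota_1(\alpha)\xi\varepsilon^{-1}\equiv\iota_0(\alpha s)$. That is, $\iota_1\equiv\iota_0\bmod\nu\cO_p$ on $\cO_{K,p}$.

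It follows that $\iota_1=u^{-1}\iota_0u$ for some $u\in U_{\nu_0,p}$. For $p\nmid\nu$ this holds because $\Z_p^2$ is a free $\cO_{K,p}$-module under either embedding. For $p\mid\nu$ take $u=\frac12(1+\iota_0(\sqrt D)^{-1}\iota_1(\sqrt D))$ and note that $v_p(2D)\le4$. Finally, $u^{-1}\xi u=\xi\varepsilon^{-1}$ gives $\xi^{-1}u\xi=u\varepsilon\in U_{\nu_0,p}$. This proves \eqref{eq:supp}.

The elements of $\B$ with the same trace and norm as $\beta$ form one conjugacy class, and $\varphi_\xi$ is invariant under $U'_{\nu_0}$. Unfolding and \eqref{eq:supp} therefore give
\[
c_{\phi_\xi}(n,\nu r)=\Big(\frac{|D|}4\Big)^{\frac j2}\operatorname{vol}\big(K^\times\backslash\B_\infty^1\mathcal X\big)\int_{S^2}\Pi\cdot\hp.
\]
The volume is $\gg|\mathrm{Cl}_K|\operatorname{vol}(\B^1_\infty U'_\nu)\gg|D|^{1/2-\epsilon}/m$ by Siegel's theorem. So \eqref{eq:key} gives $\int_{S^2}\Pi\cdot\hp\ll|D|^\epsilon\eta$. Letting $\hp$ run through a basis of the harmonic polynomials of bounded degree, we conclude that $\Pi(g_\infty)\ll|D|^\epsilon\eta$.
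\end{proof}

\end{document}
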